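\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Gb}{\mathbf G}\newcommand{\Bb}{\mathbf B}\newcommand{\Tb}{\mathbf T}
\newcommand{\Ub}{\mathbf U}\newcommand{\Pb}{\mathbf P}\newcommand{\Qb}{\mathbf Q}
\newcommand{\Lb}{\mathbf L}\newcommand{\Vb}{\mathbf V}\newcommand{\Kb}{\mathbf K}
\newcommand{\Wb}{\mathbf W}\newcommand{\Hb}{\mathbf H}\newcommand{\Zb}{\mathbf Z}
\newcommand{\Hg}{\boldsymbol{\mathcal H}}\newcommand{\Fr}{\mathrm F}
\newcommand{\DD}{\mathrm D}\newcommand{\HH}{\mathbb H}\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}\newcommand{\Z}{\mathbb Z}\newcommand{\one}{\mathbf 1}
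\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\fo}{\mathfrak o}\newcommand{\fc}{\mathfrak c}
\newcommand{\Flb}{\overline{\mathbb F}_\ell}\newcommand{\Zlb}{\overline{\mathbb Z}_\ell}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\RHom}{\mathrm{RHom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\ch}{\mathrm{ch}}\newcommand{\hc}{\mathrm{hc}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\coev}{\mathrm{coev}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\unip}{\mathrm{unip}}

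\title{Jordan decomposition and the additive trace of Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract.} We give a simpler proof of Eteve's categorical Jordan decomposition for finite groups of Lie type, with all its compatibilities. Both sides are shown to be modules over one additive category, which is obtained from Soergel bimodules by generators and relations. The construction of the equivalence works for every prime $\ell\neq p$.

\tableofcontents

\section{Introduction}

\subsection{Overview}

Throughout, $\Gb$ is a connected reductive group over $k=\overline{\mathbb F}_q$, of characteristic $p$, and $\Fr$ is a bijective isogeny of $\Gb$ some power of which is a Frobenius map. We choose an $\Fr$-stable Borel pair $\Bb=\Tb\Ub$ and pinning, a prime $\ell\ne p$, and a ring $\Lambda\in\{\Flb,\Zlb,\Qlb\}$.

The Jordan decomposition relates a Lusztig series of $\Gb^\Fr$ to the unipotent representations of an endoscopic group. As an equivalence of categories it is due to \cite{BoR,BDR} when the centralizer of the parameter is a Levi subgroup, and to \cite{LY} over $\Qlb$. Eteve \cite{Ete} proved it in general when $\ell$ is not a torsion prime for the dual group. He identifies the Hecke categories of the two groups with Soergel bimodules and then takes the categorical trace of Frobenius. His proof relies on the trace theorem of \cite{Ete1}, on the Endomorphismensatz and Struktursatz of \cite{BY,BR,Gou}, and on traces of diagrams in a Morita $\infty$-category.

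We follow the same plan inside the additive category of tilting sheaves, and use none of these results. Two arguments replace them.
\begin{enumerate}
\item Soergel's functor is fully faithful for a formal reason. Duality reduces the question to morphisms out of the unit object, and these are computed by the five lemma (Lemma~\ref{lem:struktur}).
\item The morphisms between the representations attached to two tilting sheaves form an ordinary zeroth Hochschild homology group. This follows from one base change (Proposition~\ref{prop:hom}).
\end{enumerate}
Each side is then the category of modules over a category with an explicit presentation, so the compatibilities can be checked on generators.

\subsection{Jordan decomposition}

Let $\Ch(\Tb)$ be the set of characters $s:\pi_1^t(\Tb)\to\Lambda^\times$ whose order is finite and invertible in $\Lambda$, and let $\cL_s$ be the Kummer sheaf of $s$. Define $\Fr(s)$ by $\Fr_*\cL_s=\cL_{\Fr(s)}$. Let $\Phi_s$ be the system of roots $\alpha$ such that $(\alpha^\vee)^*\cL_s$ is trivial, let $\Wb_s^\circ$ be its Weyl group, and put $\Gamma_s=\mathrm{Stab}_\Wb(s)/\Wb_s^\circ$.

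The $\Fr$-stable $\Wb$-orbits $\fo\subset\Ch(\Tb)$ index the geometric series. For such an orbit, $\Xi_\fo$ is the groupoid with objects $\fo$ whose arrows $s'\to s$ are the cosets $w\Wb_{s'}^\circ$ with $ws'=s$. The endoscopic groupoid $\Hg_\fo$ of \cite[\S10]{LY} is a groupoid in varieties with objects $\fo$ and $\pi_0(\Hg_\fo)=\Xi_\fo$, and it carries a Frobenius. Its identity component at $s$ is the reductive group $\Hb_s^\circ$ with torus $\Tb$ and roots $\Phi_s$. Its arrows $s'\to s$ that normalize $\Tb$, taken modulo $\Tb$, are the $w\in\Wb$ with $ws'=s$.

We write $\cL_\Fr$ for the stack of arrows $\Fr(s)\to s$ modulo $\Fr$-conjugation. The components of $\cL_\Fr\Xi_\fo$ are the rational classes in $\fo$. Over each of them, $\cL_\Fr\Hg_\fo$ is the classifying stack of the group of fixed points of a Frobenius $\Fr'$ on a possibly disconnected reductive group $\Hb_s$. A sheaf on it is \emph{unipotent} if its restrictions to the groups $(\Hb_s^\circ)^{\Fr'}$ lie in the series of the trivial character.

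The last four compatibilities in the list (vi), (ix), (x), (xi) below use the condition
\begin{equation}\tag{$*$}
\ell\text{ is invertible in }\Lambda,\quad\text{or}\quad X^*(\Tb)/\Z\Phi_s\text{ has no $\ell$-torsion for }s\in\fo .
\end{equation}
It holds when $\ell$ is not a torsion prime for the dual group, because $\Phi_s^\vee$ is a closed subsystem of $\Phi^\vee$. It passes to standard Levi subgroups.

\begin{thm}[Jordan decomposition]\label{thm:main}
Let $\ell\neq p$. In {\rm(vi)}, {\rm(ix)}, {\rm(x)} and {\rm(xi)}, assume $(*)$.
\begin{enumerate}
\item We have $\DD(\Lambda\Gb^\Fr)=\bigoplus_\fo\DD^\fo(\Lambda\Gb^\Fr)$. The summand $\fo$ is generated by the Deligne--Lusztig complexes $e_s\mathrm R\Gamma_c(Y(\dot w),\Lambda)$ with $s\in\fo$ and $w\Fr(s)=s$.
\item This summand carries a canonical action of $\DD(\cL_\Fr\Xi_\fo)$, which splits it into rational series. Each is generated by the complexes for which $(s,w)$ lies in the corresponding component.
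\item There is a $\DD(\cL_\Fr\Xi_\fo)$-linear equivalence $\EE_\fo:\DD^\fo(\Lambda\Gb^\Fr)\simeq\DD^\unip(\cL_\Fr\Hg_\fo)$. Under $(*)$ it depends, up to isomorphism, only on the pinning of $\Gb$.
\item It matches each rational series with the corresponding component of $\cL_\Fr\Hg_\fo$.
\item For a standard parabolic $\Pb=\Lb\Ub_\Pb$, the category of sheaves on $\cY_\Pb=(\Ub_\Pb\backslash\Gb/\Fr\Ub_\Pb)/\Ad_\Fr\Lb$ is a sum of series, which glue the series of Lusztig's strata. There is an equivalence $\EE_\Pb:\DD^\fo(\cY_\Pb)\simeq\DD^\unip(\cY_\Pb^{\Hg})$, where $\cY_\Pb^{\Hg}$ is the same stack for $\Hg_\fo$.
\item Suppose that $\Fr_v=\Ad(\dot v)\Fr$ stabilizes $\Lb$, with $v$ minimal in $\Wb_\Lb v$. Let $\fo^\Lb\subset\fo$ be an $\Fr_v$-stable $\Wb_\Lb$-orbit. Then Deligne--Lusztig induction satisfies $\EE_\fo\circ\mathrm R_{\dot v,\Pb}\cong\mathrm R^{\Hg}_{\dot v,\Pb}\circ\EE_{\fo^\Lb}$, where $\EE_{\fo^\Lb}$ is defined by a suitable $\Fr_v$-stable pinning of $\Lb$.
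\item $\EE_\fo$ sends the cohomology of Deligne--Lusztig varieties, with or without compact supports, to that of Deligne--Lusztig varieties.
\item $\EE_\fo$ is $t$-exact.
\item Suppose that $\Gb$ has connected centre, so that $\cL_\Fr\Hg_\fo=\pt/\Hb^\Fr$ with $\Hb$ connected. Let $\fo'$ be an $\Fr$-stable orbit over $\Qlb$ whose prime-to-$\ell$ part is $\fo$. Then $\EE_\fo[1/\ell]$ sends the series $\fo'$ to the series of $\Hb^\Fr$ given by the $\ell$-part of $\fo'$. Its composite with the Jordan decomposition of that series is $\EE_{\fo'}$.
\item Let $f:\Gb\to\Gb'$ be a central isogeny commuting with $\Fr$, and let $\fo'$ be an $\Fr$-stable orbit above $\fo$ that satisfies $(*)$. Consider $\Hg_\fo\xleftarrow{a}\Hg_\fo\times_{\Xi_\fo}\Xi_{\fo'}\xrightarrow{b}\Hg'_{\fo'}$ and the induced maps of loop stacks. Then $\EE_{\fo'}\circ e_{\fo'}f_!\cong e_\unip\, b_!a^*\circ\EE_\fo$, where $e$ denotes projection to a series.
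\item Let $\theta$ be a bijective isogeny of $\Gb$ that commutes with $\Fr$, preserves $(\Bb,\Tb)$, and moves the pinning by $t\in\Tb_{\rm ad}^\Fr$. Then $\EE_{\theta\fo}\circ\theta_*\cong\cL_\theta\otimes(\theta_*\circ\EE_\fo)$. Here $\cL_\theta$ is the rank one local system on $\cL_\Fr\Xi_{\theta\fo}$ given by the image of $t$ under $\Tb^\Fr_{\rm ad}\to H^1(\Fr,\pi_0\Zb(\Gb))\to\Hom(\Gamma_s^\Fr,\Lambda^\times)$.
\end{enumerate}
\end{thm}

These are the eleven points of the main theorem of \cite[\S1.3]{Ete}, in the same order. Points (i) and (ii) recover the classical series. Eteve conjectures that the equivalence exists for all $\ell\ne p$, and (iii) confirms this. Without $(*)$ we do not claim that it is canonical.

\begin{rque}
We have made some conventions of \cite{Ete} explicit. In (vi) and (vii), cohomology is shifted by the dimension of the variety, as (viii) requires. In (vi) a pinning of $\Lb$ has to be chosen, and by (xi) the choice can matter. Ours may depend on $\fo^\Lb$, and any pinning will do if the group $\Gamma_s$ of $\Lb$ is trivial. In (x), $f_!$ is the continuous functor that agrees with $f_*$ on perfect complexes.
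\end{rque}

Points (i)--(v), (vii) and (viii) are proved in Section~\ref{sec:equiv}, points (ix)--(xi) in Section~\ref{sec:funct}, and point (vi) in Section~\ref{sec:DL}.

\subsection{Earlier work}

The passage from Hecke categories to Jordan decomposition is due to \cite{LY} and \cite{Ete}. The Whittaker construction of Soergel's functor comes from \cite{BY}, and adding equivariance to handle disconnected groups is an idea of \cite{DLYZ}. Multiplicative Soergel bimodules appear in \cite{BR,Tay,DLYZ}. Moving objects across a Hom by duality is a familiar device in Soergel theory.

Our additive trace is the twisted horizontal trace of \cite{BPW}. Theorem~\ref{thm:trace} is an additive form of the trace theorems of \cite{Ete1,Zhu,GRV}, and its proof adapts the monadic argument of \cite{BZN}. The endomorphism algebra of the trace of a generator is also studied in \cite{Ete3}. That tilting sheaves give projective representations was found in \cite{Ete2,Zhu}. Our proof of it uses the long intertwining functor in the manner of \cite{BFO,CYD}. Lemma~\ref{lem:reduction} is the reduction step behind Lusztig's stratification \cite{Lus}.

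\subsection{Notations}

\subsubsection{Coefficients}
From now on $\Lambda$ is $\cO$ or $\cO[1/\ell]$, where $\cO$ is the ring of integers of a large finite extension of $\mathbb Q_\ell$. This is enough. Our categories will be generated by compact objects whose Hom complexes are free $\Lambda$-modules in degree $0$, and this description survives extension of scalars to $\Flb$, $\Zlb$ and $\Qlb$.

\subsubsection{Sheaves}
We write $\DD(X)$ for ind-constructible sheaves. We also use pro-objects of $\DD^b_c(X)$, on which the six operations act termwise. The symbol $\int$ denotes pushforward with compact supports, and $\Fr$ acts on sheaves by $\Fr_*$. Universal homeomorphisms are treated as isomorphisms.

\subsubsection{Tilting theory}\label{sec:keller}
The usual enhancement of $\DD^b_c$ serves to form pro-objects and cones, and to apply the following standard facts \cite{Kel}. Let $\cA$ be a full additive subcategory with $\Hom(A,A'[i])=0$ for $i\neq0$. If $\cA$ is idempotent complete, the thick subcategory that it generates is $\mathrm K^b(\cA)$. If its objects are compact, the localizing subcategory that it generates is the derived category $\DD(\cA)$ of $\cA$-modules. Consider exact functors out of $\mathrm K^b(\cA)$, or continuous ones out of $\DD(\cA)$, whose values on $\cA$ have no negative Ext between them. Such functors and their natural transformations are determined by their restrictions to the ordinary category $\cA$.

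\section{Preliminaries}

\subsection{Weyl data}

To treat $\Gb$ and $\Hg_\fo$ together, let $\Kb$ be a groupoid in varieties with finitely many objects $i$, reductive automorphism groups $\Kb_i$, Borel pairs $\Tb_i\Ub_i\subset\Kb_i^\circ$, and a Frobenius preserving these pairs. We identify $\Kb$ with its variety of arrows and write $\Bb,\Tb,\Ub$ for the disjoint unions over $i$. Products and quotients are taken along matching objects, so all formulas read as they do for a group. We assume that $N_\Kb(\Tb)/\Tb$ acts faithfully on the tori.

A \emph{label} is a pair $x=(i,s)$ with $s\in\Ch(\Tb_i)$. It has a torus $\Tb_x=\Tb_i$, a root system $\Phi_x$ with positive roots $\Phi_x^+$, and a Weyl group $\Wb_x^\circ$. Fix a finite set $\fc$ of labels stable under $N_\Kb(\Tb)$ and $\Fr$. Let $\cW$ be the action groupoid of $N_\Kb(\Tb)/\Tb$ on $\fc$, and let $\Xi$ be its quotient by the groups $\Wb_x^\circ$. An arrow $x'\to x$ is \emph{positive} if it sends $\Phi_{x'}^+$ to $\Phi_x^+$. Lengths are always measured in the root systems of $\Kb$.

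We call $(\cW,(\Tb_x,\Phi_x^+)_x,\Fr)$ the \emph{Weyl datum} of $(\Kb,\fc)$. By the description of $\Hg_\fo$,
\begin{equation}\label{eq:same}
(\Gb,\fo)\text{ and }(\Hg_\fo,\{(s,1):s\in\fo\})\text{ have the same Weyl datum.}
\end{equation}

\begin{lem}\label{lem:roots}
Every positive arrow is a product of arrows of length zero and of simple reflections $\sigma_\gamma$ with $\gamma$ not in the root system of the source label. Every simple root of $\Phi_x$ is sent to a simple root of $\Kb$ by a positive arrow.
\end{lem}
\begin{proof}
Let $w$ be positive with source $x$, and let $\gamma$ be simple with $w\gamma<0$. Then $\gamma\notin\Phi_x$, so $\sigma_\gamma$ and $w\sigma_\gamma$ are positive. We conclude by induction on the length.

Let $\alpha$ be simple in $\Phi_x$ but not in $\Kb$, and choose $\gamma$ simple in $\Kb$ with $\langle\alpha,\gamma^\vee\rangle>0$. Distinct simple roots of $\Phi_x$ pair nonpositively, so $\gamma\notin\Phi_x$. Thus $\sigma_\gamma$ is positive, and it lowers the height of $\alpha$.
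\end{proof}

\subsection{Component groups}\label{sec:gamma}

Let $z\in\Zb(\Gb)$, and lift it to a point $\hat z$ of the universal tame cover of $\Tb$. The formula $\chi_z(w)=s(w\hat z-\hat z)$ defines a character of $\Gamma_s$. We use Steinberg's theorem \cite[\S9]{Ste} that $\Gamma_s$ embeds in the dual of $\pi_0\Zb(\Gb)$ through this pairing. Thus $\Gamma_s$ is abelian and each of its characters is some $\chi_z$. The order of $\chi_z$ divides that of $s$, so $|\Gamma_s|$ is invertible in $\Lambda$.

\subsection{Pinnings}

A \emph{pinning} of $\Kb$ consists of generic Artin--Schreier sheaves $\psi_i$ on the groups $\Ub_i^-$, and a multiplicative section of $\Kb\to\pi_0\Kb$ whose values preserve the Borel pairs and the $\psi_i$. For $\Gb$ this is the usual notion.

Let $\Zb_s$ be the centre of $\Hb_s^\circ$. A \emph{weak pinning} of $\Hg_\fo$ is a pinning of the quotient of $\Hg_\fo$ by the groups $\Zb_s[m]$, for some $m$ invertible in $\Lambda$ and in $k$. Two weak pinnings are identified if they agree after enlarging $m$.

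\begin{lem}\label{lem:pin}
The torus $\prod_{s\in\fo}\Tb$ acts transitively on the weak pinnings of $\Hg_\fo$, and there is an $\Fr$-stable one. If $\Gamma_s=1$, the same holds for pinnings.
\end{lem}
\begin{proof}
The torus acts transitively on the families $\psi$, with stabilizer $\prod\Zb_s$. For fixed $\psi$, the arrows preserving the Borel pairs and $\psi$ form an extension of $\Xi_\fo$ by the groups $\Zb_s(k)$. Let $\bar Z_s$ be the quotient of $\Zb_s(k)$ by its elements of order invertible in $\Lambda$. Weak pinnings are the splittings of the induced extension by $\bar Z$. Multiplication by $|\Gamma_s|$ is bijective on $\bar Z_s$, so $H^2(\Xi_\fo,\bar Z)=H^1(\Xi_\fo,\bar Z)=0$. This gives existence and transitivity, and Lang's theorem gives a fixed point of $\Fr$. If $\Gamma_s=1$ we can argue with $\Zb_s(k)$ itself.
\end{proof}

\section{Free monodromic Hecke categories}

\subsection{Recollections}

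Let $R_\Tb$ be $\cO[[\pi_1^\ell(\Tb)]]$ if $\Lambda=\cO$. Otherwise let it be the completion of $\cO[[\pi_1^\ell(\Tb)]][1/\ell]$ at the augmentation ideal. It is a power series ring over $\Lambda$ in $r=\dim\Tb$ variables, with augmentation ideal $I$. A generator of $\pi_1^t(\mathbb G_m)$ gives elements $e^\lambda\in 1+I$ for $\lambda\in X_*(\Tb)$, and we put $a_\alpha=e^{\alpha^\vee}-1\neq0$. The sheaf $\hL_x$ is the pro-local system $\cL_s\otimes R_{\Tb_x}/J$, where $J$ runs over the ideals whose quotient is finite over $\Lambda$.

Put $R=\prod_{x\in\fc}R_{\Tb_x}$. For $w:x'\to x$, let $R_w$ be the $R$-bimodule $R_{\Tb_x}$ with right action through $w$. Since $\cW$ acts faithfully and each factor of $R$ is a domain,
\begin{equation}\label{eq:faithful}
\Hom(R_w,R_v)=0\quad\text{for }w\neq v.
\end{equation}

On $\Ub\backslash\Kb/\Ub$ we have the convolution $(A*A')(g)=\int_{h\in\Kb/\Ub}A(h)\otimes A'(h^{-1}g)$. We also have $\Delta_w=j_{w!}\hL[2r+\ell(w)]$ and $\nabla_w=j_{w*}\hL[2r+\ell(w)]$ for $w\in\cW$. The Hecke category $\HH$ is the thick subcategory generated by the $\Delta_w$. The ring $R$ acts on it by left and right monodromy. We put $\one_x=\Delta_{1_x}$ and $\one=\bigoplus_x\one_x$.

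We use the following foundational facts. See \cite{BY,BR,Gou} over a field and \cite{Ete1,Zhu} for integral coefficients.
\begin{itemize}
\item[(H0)] Let $\pi$ be a torsor under a torus. On monodromic complexes, $\pi_!$ commutes with $*$-pushforward along any base change.
\item[(H1)] $\RHom(\Delta_w,\nabla_v)$ is $R_w$ if $w=v$, and is zero otherwise.
\item[(H2)] The unit is $\one$. If lengths add, then $\Delta_w*\Delta_v\cong\Delta_{wv}$ and $\nabla_w*\nabla_v\cong\nabla_{wv}$. The objects $\Delta_w$ and $\nabla_{w^{-1}}$ are mutually inverse.
\item[(H3)] Let $\sigma=\sigma_\alpha$ be a simple reflection with source $x$. The cone of $\Delta_\sigma\to\nabla_\sigma$ is zero if $\alpha\notin\Phi_x$, and is the cone of $a_\alpha:\one_x\to\one_x$ otherwise.
\item[(H4)] Let $\Kb$ be pinned. Restriction to $\Tb$ is an equivalence on $(\Ub^-\rtimes\pi_0\Kb,\psi)$-equivariant sheaves on $\Kb/\Ub$. Let $\delta_x$ correspond to $\hL_x$, and put $\delta=\bigoplus\delta_x$. Then $\RHom(\delta,\delta)=R$, and $\delta_x*\Delta_w\cong\delta_{x'}\cong\delta_x*\nabla_w$ for $w:x'\to x$.
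\end{itemize}
Their proofs are calculations on tori and in rank one, and they apply termwise to our pro-objects. Fact (H0) is the K\"unneth formula. Indeed, locally on the base (and after reduction, if $\Lambda=\cO$) monodromic complexes are built from external products with Kummer sheaves. Fact (H1) and the unit property follow from adjunction, the Koszul complex and the Artin--Rees lemma. The inverse in (H2) comes from the vanishing of the cohomology of a tame local system on $\mathbb G_m$ extended by $!$ at $0$ and by $*$ at $\infty$. Fact (H3) computes the cohomology of inertia along a divisor. In (H4), $\psi$ is nontrivial on the stabilizers outside the open cell. Moreover $\mathrm R\Gamma_c(\mathbb G_m,\psi\otimes M)$ lies in degree $1$ and has the same rank as $M$, for $M$ tame.

\subsection{Tilting sheaves}

Let $\alpha\in\Phi_x$ be a simple root of $\Kb$. By (H3) we can form the homotopy fibre product $T_\alpha$ of $\nabla_\sigma$ and $\one_x$ over the cone of $a_\alpha$. It lies in triangles
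\begin{equation}\label{eq:T}
\Delta_\sigma\to T_\alpha\to\one_x,\qquad \one_x\to T_\alpha\to\nabla_\sigma,
\end{equation}
and the composite $\one_x\to T_\alpha\to\one_x$ is $a_\alpha$. The \emph{elementary} objects are the $T_\alpha$, and the $\Delta_w\cong\nabla_w$ with $w$ of length zero or $w=\sigma_\alpha$, $\alpha\notin\Phi_x$. Let $\cT$ be their closure under convolution, sums and summands. Let $\HH^\Delta$ (resp.\ $\HH^\nabla$) be the closure of the $\Delta_w$ (resp.\ the $\nabla_w$) under extensions and summands.

\begin{lem}\label{lem:tilt}
Both $\HH^\Delta$ and $\HH^\nabla$ are stable under convolution with $\cT$ on either side. We have $\HH=\mathrm K^b(\cT)$ and $\cT=\HH^\Delta\cap\HH^\nabla$. The category $\cT$ is rigid and has an additive generator.
\end{lem}
\begin{proof}
By (H2), the object $T_\alpha*\nabla_w$ is an extension of $\nabla_w$ and $\nabla_{\sigma w}$. To see this, use the second triangle of \eqref{eq:T} if $\sigma w>w$, and the first otherwise. The other cases are similar. Hence $\cT\subset\HH^\Delta\cap\HH^\nabla$, and (H1) shows that $\cT$ has no Ext in nonzero degrees.

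Choose for each $w$ one product of elementary objects along a reduced word. By triangularity these products generate $\HH$. Hence $\HH=\mathrm K^b(\cT')$, where $\cT'$ consists of the summands of their sums. An object of $\HH^\Delta\cap\HH^\nabla$ has no higher Ext to or from $\cT'$, so it lies in $\cT'$. Thus $\cT'=\cT=\HH^\Delta\cap\HH^\nabla$.

Finally, dualizable objects form a thick subcategory. So $\HH$ is rigid by (H2), and duality exchanges $\HH^\Delta$ and $\HH^\nabla$.
\end{proof}

We write $\ev:A^\vee*A\to\one$ and $\coev:\one\to A*A^\vee$ for the duality maps.

\subsection{Soergel realization}

For $\alpha\in\Phi_x$, define the bimodule
\[B_\alpha=\{(f,g)\in R_{1_x}\oplus R_{\sigma_\alpha}: f\equiv g \bmod a_\alpha\}.\]
Let $\SBim$ be the category of $R$-bimodules generated, under tensor products, sums and summands, by the $B_\alpha$ with $\alpha$ simple in $\Phi_x$ and the $R_w$ with $w$ positive. It depends only on the Weyl datum. By \eqref{eq:faithful} it is the direct sum of blocks indexed by the arrows of $\Xi$.

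Suppose that $\Kb$ is pinned. Let $\HH^0$ consist of the $A$ such that $\delta*A$ is a finite sum of objects $\delta_x$. By (H4) it contains the $\Delta_w$ and $\nabla_w$, and it is closed under extensions, summands and convolution. On $\HH^0$ we define
\[\VV(A)=\Hom(\delta,\delta*A).\]
This functor is monoidal, through $f\otimes g\mapsto(f*A')\circ g$ for $f\in\VV(A)$ and $g\in\VV(A')$. It sends triangles to short exact sequences, and $\VV(\Delta_w)\cong R_w\cong\VV(\nabla_w)$. An $\Fr$-stable pinning gives a \emph{Frobenius structure}, that is, a monoidal isomorphism $\VV\Fr\cong\Fr\VV$.

For a weak pinning of $\Hg_\fo$, we first push forward to the pinned quotient and take the unipotent summand. This operation is monoidal. It preserves $R$, $\Delta_w$ and $\nabla_w$, because $m$ is invertible in $\Lambda$. We obtain a functor $\VV$ with the same properties, which does not change when $m$ is enlarged.

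\begin{lem}\label{lem:struktur}
The map $\Hom(M,N)\to\Hom(\VV M,\VV N)$ is bijective if $M\in\HH^\Delta$ and $N\in\cT$, or if $M\in\cT$ and $N\in\HH^\nabla$.
\end{lem}
\begin{proof}
Monoidal functors preserve duals, and $N*M^\vee\in\HH^\nabla$ in both cases. So we may assume that $M=\one$ and $N\in\HH^\nabla$. For $N=\nabla_w$ the claim follows from (H1) and \eqref{eq:faithful}. On $\HH^\nabla$, the functor $\Hom(\one,-)$ is exact and $\Hom(R,\VV(-))$ is left exact. By the five lemma the claim passes to extensions, and it clearly passes to summands.
\end{proof}

\begin{thm}\label{thm:soergel}
The functor $\VV$ is a monoidal equivalence $\cT\simeq\SBim$.
\end{thm}
\begin{proof}
It is fully faithful by Lemma~\ref{lem:struktur}. By \eqref{eq:T}, the map $\VV(T_\alpha)\to R_{1_x}\oplus R_\sigma$ is onto each factor. The kernel of the second projection maps isomorphically onto $a_\alpha R_{1_x}$. So $\VV(T_\alpha)$ is the fibre product of the two factors along an isomorphism of their quotients by $a_\alpha$. This isomorphism is multiplication by a unit, which lifts to the local ring $R_{\Tb_x}$. Hence $\VV(T_\alpha)\cong B_\alpha$. Since $R_w\otimes B_\alpha\otimes R_{w^{-1}}\cong B_{w\alpha}$, Lemma~\ref{lem:roots} shows that the image is $\SBim$.
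\end{proof}

\begin{corol}\label{cor:endo}
An $\Fr$-stable weak pinning of $\Hg_\fo$ gives a monoidal equivalence $\epsilon:\cT^\Gb\simeq\cT^{\Hg}$ with a Frobenius structure. It respects blocks and standard Levi subgroups. Its extension to $\HH=\mathrm K^b(\cT)$ sends $\Delta_w$ to $\Delta_w$ and $\nabla_w$ to $\nabla_w$.
\end{corol}
\begin{proof}
Combine \eqref{eq:same} with Theorem~\ref{thm:soergel}. For a Levi $\Lb$, the last step of the proof of that theorem shows that $\VV(\cT_\Lb)$ is generated by the $B_\alpha$ and $R_w$ belonging to $\Lb$, on both sides. The object $\Delta_w$ is determined by the functor $\RHom(\Delta_w,-)$ on $\cT$. This is concentrated in degree $0$ and equals $\Hom(R_w,\VV(-))$ by Lemma~\ref{lem:struktur}. The case of $\nabla_w$ is dual.
\end{proof}

\subsection{Frobenius structures}

This subsection is needed only for the assertions that assume $(*)$. Two Frobenius structures differ by a monoidal automorphism of the identity of $\SBim$. We call such an automorphism \emph{inner} if it is $m\mapsto\rho m\rho^{-1}$ for some $\rho\in R^\times$. We call it \emph{scalar} if it acts on each block $\beta$ by $\chi(\beta)$, for a functor $\chi:\Xi\to\Lambda^\times$. Up to inner automorphisms, $\chi$ is determined by the characters it induces on the groups $\Gamma_s$.

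We use the following form of the Pittie--Steinberg theorem \cite[Proposition 2.2]{HLS}. Let $X$ be the character lattice of a reductive group with simply connected derived subgroup and Weyl group $W$. Then $\Z[X]$ is free over $\Z[X]^W$, and its $\Z[X]^W$-linear endomorphisms are generated by $\Z[X]$ and the Demazure operators.

\begin{lem}\label{lem:aut}
Under $(*)$, every monoidal automorphism $u$ of the identity of $\SBim$ is the product of an inner and a scalar one.
\end{lem}
\begin{proof}
Over the total ring of fractions of $R$, every object is a sum of the simple bimodules attached to the $R_w$. So $u$ acts on the $w$-part by a scalar $u_w$, and $u_{wv}=u_w\,w(u_v)$. As $u^{\pm1}$ acts on the generators of $\SBim$, each $u_w$ is a unit, and $u_{\sigma_\alpha}\equiv1\bmod a_\alpha$ for $\alpha$ simple in $\Phi_x$.

Fix $x$, and let $\Wb_x^\circ$ act on $R_{\Tb_x}$ by $w\star f=u_w\,w(f)$. By the congruence, the Demazure operators
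\[f\mapsto\frac{f-e^{-\alpha^\vee}\sigma_\alpha\star f}{1-e^{-\alpha^\vee}}\]
preserve $R_{\Tb_x}$. By $(*)$, the lattice $X_*(\Tb_x)$ has an overlattice $X$, of index invertible in $\Lambda$, to which the theorem above applies for $\Phi_x^\vee$. The map $\lambda\mapsto e^\lambda$ extends uniquely to $X\to1+I$. Thus $R_{\Tb_x}$ is a module over the matrix ring $\End_{\Z[X]^{\Wb_x^\circ}}(\Z[X])$. By Morita theory it is generated over $\Z[X]$ by $\star$-invariant elements. As it is local, one of these elements is a unit $\rho_x$.

Now $u_w=\rho_x/w(\rho_x)$ on $\Wb_x^\circ$. After dividing by an inner automorphism, $(u_w)$ is therefore a cocycle of $\Xi$ with values in $\Lambda^\times\times(1+I)^{\Wb_x^\circ}$. The second factor is uniquely $|\Gamma_s|$-divisible, so that component is a coboundary, and hence is inner.
\end{proof}

\begin{lem}\label{lem:change}
Any two pinnings of $\Gb$, or weak pinnings of $\Hg_\fo$, give monoidally isomorphic functors $\VV$. Assume $(*)$, and suppose that both are $\Fr$-stable and conjugate under $t$. Put $z=t^{-1}\Fr(t)$. Up to an inner automorphism, the Frobenius structures then differ by $\chi_z$ for $\Gb$, and they agree for $\Hg_\fo$.
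\end{lem}
\begin{proof}
For $\Hg_\fo$ we use Lemma~\ref{lem:pin} and pass to a quotient on which both are pinnings. In both cases the two functors differ by $\Ad(t)^*$, which is conjugation by the $t$-translate of $\one$. A lift $\hat t$ of $t$ to the universal tame cover identifies this translate with $\one$. So it gives a monoidal isomorphism $\Ad(t)^*\cong\mathrm{id}$.

In the $\Fr$-stable case $z$ fixes a pinning, so it is central. The Frobenius structures differ by the automorphism of $\Ad(z)^*=\mathrm{id}$ attached to $\hat z=\Fr\hat t-\hat t$. For $w$ fixing a label, this acts on $\Delta_w$ by the monodromy along $w\hat z-\hat z$. Modulo $I$ this is $\chi_z(w)$ for $\Gb$, and it is $1$ for unipotent labels. We conclude by Lemma~\ref{lem:aut}.
\end{proof}

Comparing the two structures in the opposite order inverts $\chi_z$. In (xi), the sign of the pairing is the one given by this lemma.

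\section{Parabolic character sheaves}

\subsection{Horocycle stacks and functors}\label{sec:horo}

Let $\Pb=\Lb\Ub_\Pb$ be a standard parabolic of $\Kb$. For $\Hg_\fo$, this means that $\Lb$ is the endoscopic groupoid, on the set $\fo$, of a standard Levi of $\Gb$. Put $\Vb=\Lb\cap\Ub$ and $\cX=\Ub_\Pb\backslash\Kb/\Fr\Ub_\Pb$, and let $\Lb$ act on the right of $\cX$ through $\Fr$. Then $\Vb\backslash\cX/\Vb=\Ub\backslash\Kb/\Ub$ and $\cY_\Pb=\cX/\Ad\Lb$. In particular $\cY_\Kb=\cL_\Fr\Kb$, which is $\pt/\Gb^\Fr$ for $\Kb=\Gb$. The correspondence
\[\Vb\backslash\cX/\Vb\xleftarrow{\ \beta\ }\cX/\Ad\Vb\xrightarrow{\ \alpha\ }\cX/\Ad\Lb\]
defines $\tau_\Pb=\alpha_!\beta^*$, with right adjoint $\beta_*\alpha^!$. Explicitly, $\tau_\Pb(A)(y)=\int_{l\in\Lb/\Vb}A(l^{-1}y\Fr(l))$.

For $Z\in\HH_\Lb\subset\HH$ and $A\in\HH$, both $\tau_\Pb(Z*A)$ and $\tau_\Pb(A*\Fr Z)$ are equal to
\[y\mapsto\int_{(l,l')\in(\Lb/\Vb)^2}Z(l^{-1}l')\otimes A(l'^{-1}y\Fr(l)).\]
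This gives isomorphisms $c_{Z,A}:\tau_\Pb(Z*A)\to\tau_\Pb(A*\Fr Z)$ such that
\begin{equation}\label{eq:rel}
c\text{ is natural in $Z$ and $A$},\qquad c_{\one,A}=\mathrm{id},\qquad c_{Z*Z',A}=c_{Z',A*\Fr Z}\circ c_{Z,Z'*A}.
\end{equation}

For $\Qb\subset\Pb$, let $\ch_{\Qb\subset\Pb}$ be pull-push along $\cY_\Qb\leftarrow\cX/\Ad(\Lb\cap\Qb)\to\cY_\Pb$. The first map is smooth and the second is smooth and proper. So $\ch_{\Qb\subset\Pb}$ has a continuous right adjoint $\hc_{\Qb\subset\Pb}$. By base change, $\ch_{\Qb\subset\Pb}\tau_\Qb=\tau_\Pb$, compatibly with $c$.

The functor $\tau_\Bb$ integrates over $\Tb$. On the stratum $w$, it integrates $\hL_x[2r]$ along a Lang isogeny. The result is computed by a Koszul complex. It is zero unless $w$ is an arrow $\Fr(x)\to x$, and in that case it is the projective module $e_s\Lambda\Tb^{w\Fr}$ in degree $0$. Using (H0) for the second formula, we get
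\begin{equation}\label{eq:tauB}
\tau_\Bb\Delta_w=j_{w!}\,e_s\Lambda\Tb^{w\Fr}[\ell(w)],\qquad\tau_\Bb\nabla_w=j_{w*}\,e_s\Lambda\Tb^{w\Fr}[\ell(w)].
\end{equation}
It follows that $\tau_\Pb$ sends $\HH$ to compact constructible objects. It also follows that $\tau_\Kb\Delta_w=e_s\mathrm R\Gamma_c(Y(\dot w))[\ell(w)]$ and $\tau_\Kb\nabla_w=e_s\mathrm R\Gamma(Y(\dot w))[\ell(w)]$.

Finally, let $v$ be as in Theorem~\ref{thm:main}(vi). For $\Hg_\fo$ we use lifts $\dot v$ in $\Hg_\fo$. Pull back along $\Pb\dot v\Fr(\Pb)\to\Lb$, $ul\dot vu'\mapsto l$, extend by zero, and shift by $[\ell(v)]$. This defines fully faithful functors
\[\jmath:\HH_\Lb\to\HH,\qquad\iota:\DD(\cL_{\Fr_v}\Lb)\to\DD(\cY_\Pb).\]
The maps used are $\Lb\times\Lb$-equivariant when the right action on $\Lb$ is through $\Fr_v$. Hence $\jmath$ is a functor of $\HH_\Lb$-bimodules, $\jmath(Z)=Z*\Delta_v$, and $\iota\tau_\Lb=\tau_\Pb\jmath$ compatibly with $c$. Deligne--Lusztig induction is $\mathrm R_{\dot v,\Pb}=\ch_{\Pb\subset\Kb}\circ\iota$.

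\subsection{The additive trace}

\begin{defi}
The category $\tr_\Lb(\cT)$ is the $\Lambda$-linear category obtained from $\cT$ by adjoining isomorphisms $c_{Z,A}:Z*A\to A*\Fr Z$, for $Z\in\cT_\Lb$ and $A\in\cT$, subject to \eqref{eq:rel}.
\end{defi}

Thus $\tau_\Pb$ factors through $\tr_\Lb(\cT)$. A monoidal equivalence with a Frobenius structure that preserves $\cT_\Lb$ induces an equivalence of these traces.

Taking $Z=\one_x$ shows that an object in the block $\beta$ becomes zero unless $\beta$ is an arrow $\Fr(x)\to x$. The remaining blocks are the objects of the groupoid $\cL_\Fr\Xi$. If $Z$ lies in the block $\gamma$, we give $c_{Z,A}$ the degree $\gamma^{-1}$. The relations are homogeneous, so $\tr_\Lb(\cT)$ is \emph{graded by} $\cL_\Fr\Xi$. Consequently a module over it can be tensored with a local system on $\cL_\Fr\Xi$.

\begin{lem}\label{lem:twist}
Changing a Frobenius structure by an inner automorphism does not change the induced equivalence, up to isomorphism. Changing it by a scalar automorphism $\chi$ tensors the equivalence with the pullback of $\chi$ to $\cL_\Fr\Xi$.
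\end{lem}
\begin{proof}
The new equivalence differs from the old one by letting the automorphism act on the factor $\Fr Z$ after $c_{Z,A}$. In the scalar case this is the claim. In the inner case, naturality of $c$ shows that this is conjugation by the right action of $\rho$ on the objects of $\cT$.
\end{proof}

Let $Z$ be an additive generator of $\cT_\Lb$, and put $\cE=\End(Z)$. For $A,A'\in\cT$, consider the $\cE$-bimodule $N=\Hom(A,Z*A'*\Fr Z^\vee)$. For any $Y\in\cT_\Lb$ and $f:A\to Y*A'*\Fr Y^\vee$, put
\[[f]=(\ev*A')\circ c^{-1}_{Y^\vee,Y*A'}\circ f\in\Hom_{\tr_\Lb(\cT)}(A,A').\]

\begin{lem}\label{lem:span}
The map $f\mapsto[f]$ induces a surjection $N/[\cE,N]\to\Hom_{\tr_\Lb(\cT)}(A,A')$.
\end{lem}
\begin{proof}
By naturality of $c$, a morphism may be moved from the factor $Y$ to the factor $\Fr Y^\vee$ without changing $[f]$. So commutators map to zero, and the image of $N$ contains the $[f]$ for all $Y$. These elements are closed under composition, since $[g][f]=[(Y*g*\Fr Y^\vee)f]$. They include the morphisms of $\cT$, by taking $Y=\one$. Finally, \eqref{eq:rel} and the duality identities give $c_{Y,A}=[Y*A*\Fr(\coev)]$ and $c^{-1}_{Y^\vee,A}=[\coev*A*\Fr Y^\vee]$.
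\end{proof}

\subsection{The trace theorem}

\begin{prop}\label{prop:hom}
The complex $\RHom(\tau_\Pb A,\tau_\Pb A')$ lies in degrees $\le0$, and $f\mapsto\tau_\Pb[f]$ identifies its $H^0$ with $N/[\cE,N]$.
\end{prop}
\begin{proof}
The functor $\alpha_!\beta^*$ and its right adjoint make sense for any stack with an action of $\Lb\times\Lb$. We write $\tau,\tau^R$ for those of $\cX$. We write $\tau_0,\tau_0^R$ for those of $\cX_0=\Lb/\Vb\times\Vb\backslash\Lb$.

\emph{Step 1: the kernel.} Put $\cZ=\Vb\backslash\Lb/\Vb$. Then $\Vb\backslash\cX_0/\Vb=\cZ\times\cZ$, and $(g,h)\mapsto hg$ identifies $\cX_0/\Ad\Lb$ with $\cZ$. We have $\tau_0(Y\boxtimes Y')=Y'*Y$. Let $\cD=\tau_0^R(\one)$.

Up to shift, $\alpha^!\one$ is the pullback of $\hL$ to the locus $hg\in\Bb\cap\Lb$. By base change, the $!$-restriction of $\cD$ to a Bruhat stratum $(w,w')$ vanishes unless $w'=w^{-1}$. In that case the fibres of this locus over the stratum are affine spaces. So the restriction is a shift of the pullback of $\hL$ along the multiplication $\Tb\times\Tb\to\Tb$. This pullback corresponds to the module $R$ over the regular ring $R\widehat\otimes R$, so it has a finite resolution by free monodromic local systems. Hence $\cD\in\HH_{\Lb\times\Lb}$.

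By Lemma~\ref{lem:tilt} and (H1), the object $Z\boxtimes Z^\vee$ is a tilting generator of $\HH_{\Lb\times\Lb}$, with endomorphism ring $\cE^e=\cE\widehat\otimes\cE^{\rm op}$. Adjunction gives
\begin{equation}\label{eq:diag}
\RHom(Z\boxtimes Z^\vee,\cD)=\RHom(Z^\vee*Z,\one)=\cE .
\end{equation}
So $\cD$ corresponds to the diagonal bimodule $\cE$, and $1\in\cE$ is adjoint to $\ev$.

\emph{Step 2: base change.} The stack $\Lb\times^\Vb\cX\times^\Vb\Lb$ has an action map $a$ to $\cX$, and projections $b$ to $\cX_0$ and $q$ to $\Vb\backslash\cX/\Vb$. Consider
\[\Psi=a_!(b^*(-)\otimes q^*A').\]
It is defined on the quotients by each of $\Vb\times\Vb$, $\Ad\Vb$ and $\Ad\Lb$. On the first it sends $Y\boxtimes Y'$ to $Y*A'*\Fr Y'$. On the last it sends $Y$ to $\tau(Y*A')$. It commutes with $\beta^*$ and $\alpha_!$ by base change and the projection formula. On $Y\boxtimes Y'$, the resulting isomorphism $\tau\Psi\cong\Psi\tau_0$ is $c^{-1}_{Y',Y*A'}$, because both come from the same double integral.

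We claim that its mate $\Psi\tau_0^R(\one)\to\tau^R\Psi(\one)$ is an isomorphism. The functor $\Psi$ commutes with $\alpha^!$, since $\alpha$ is smooth. It remains to treat $\beta_*$. On the smooth cover $\Lb\times\cX\times\Lb$, the functor $b^*(-)\otimes q^*A'$ is an external product with $A'$. So it commutes with $\beta_*$ by smooth base change and the K\"unneth formula. The map $a$ is a $\Tb\times\Tb$-torsor followed by a proper map, and our sheaves are monodromic for this torsor because $\one$ and $A'$ are. So $a_!$ commutes with $\beta_*$ by (H0). This proves the claim, that is, $\tau^R\tau A'=\Psi(\cD)$.

\emph{Step 3: conclusion.} The object $\Psi(Z\boxtimes Z^\vee)$ is tilting, so $\RHom(A,\Psi(Z\boxtimes Z^\vee))=N$. By Step 2 and \eqref{eq:diag},
\[\RHom(\tau A,\tau A')=\RHom(A,\Psi\cD)=\cE\otimes^{\mathrm L}_{\cE^e}N .\]
The ring $\cE^e$ is complete and noetherian, so the kernel of $\cE^e\to\cE$ is generated by the elements $e\otimes1-1\otimes e$. Thus $H^0=N/[\cE,N]$. The map $N\to H^0$ is induced by the adjoint of $\ev$. By the definition of a mate, it is $f\mapsto\tau[f]$.
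\end{proof}

Call a sheaf on $\cY_\Pb$ perverse if its pullback to $\Kb$, shifted by $[\dim\Pb]$, is perverse. For $\Pb=\Kb$ this means that it lies in degree $0$.

\begin{prop}\label{prop:perv}
For $A\in\cT$, the reduction of $\tau_\Pb(A)$ to the residue field of $\Lambda$ is perverse.
\end{prop}
\begin{proof}
We reduce all sheaves without changing notation. Let $w$ be the longest element of the Weyl group of $\Lb^\circ$, and let $n=\ell(w)$. By Lemma~\ref{lem:tilt}, $A_1=A*\Fr\nabla_w$ lies in $\HH^\nabla$. Moreover $\tau_\Pb(A)\cong\tau_\Pb(\Delta_w*A_1)$, by $c$.

In the double integral of Section~\ref{sec:horo}, only pairs $(l\Vb,l\dot wt\Vb)$ with $l\in\Lb$ and $t\in\Tb$ contribute. Integrating over $t$ is convolution with the unit. Therefore
\[\tau_\Pb(A)(y)=\int_{l\in\Lb}A_1(\dot w^{-1}l^{-1}y\Fr(l))\,[n].\]
We integrate first along the fibres of $\Lb\to\Lb/\Tb$. This replaces $A_1$ by its pushforward to the quotient of $\Kb$ by a twisted conjugation action of $\Tb$. As in \eqref{eq:tauB}, this pushforward is built by extensions and summands from sheaves $j_{w'*}M[\ell(w')]$, with $M$ a local system. Pull it back along the smooth map from $\Kb\times\Lb/\Tb$ and shift by $[\dim\Bb+2n]$. The result lies in ${}^p\DD^{\ge0}$. The variety $\Lb/\Tb$ is affine and $\dim\Pb=\dim\Bb+n$. So Artin's vanishing theorem gives $\tau_\Pb(A)\in{}^p\DD^{\ge0}$.

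By \eqref{eq:T} and (H2), every standard object lies in $\mathrm K^{\ge0}(\cT)$. So the same bound holds for standard objects, with any labels. Verdier duality commutes with $\ch_{\Bb\subset\Pb}$, and it exchanges the two formulas \eqref{eq:tauB} while inverting $s$. Hence $\tau_\Pb$ sends costandard objects, and therefore $A$, into ${}^p\DD^{\le0}$.
\end{proof}

Let $\DD^\fc(\cY_\Pb)$ be the localizing subcategory generated by $\tau_\Pb(\HH)$.

\begin{thm}\label{thm:trace}
The functor $\tau_\Pb$ is fully faithful on $\tr_\Lb(\cT)$. The Hom complexes between its values are free $\Lambda$-modules in degree $0$. It induces an equivalence
\[\DD(\tr_\Lb(\cT))\simeq\DD^\fc(\cY_\Pb).\]
For $\Pb=\Kb$, the objects $\tau_\Kb(A)$ with $A\in\cT$ are projective representations.
\end{thm}
\begin{proof}
Full faithfulness follows from Lemma~\ref{lem:span} and Proposition~\ref{prop:hom}. The Hom complexes are perfect over $\Lambda$ and lie in degrees $\le0$. By Proposition~\ref{prop:perv} their reductions lie in degrees $\ge0$. So they are free modules in degree $0$, and Section~\ref{sec:keller} gives the equivalence. Finally, a perfect complex of representations of a finite group whose reduction lies in degree $0$ is a projective module, because group algebras over a field are self-injective.
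\end{proof}

\subsection{Generation}

\begin{lem}\label{lem:reduction}
Let $\Kb$ be a connected group and let $w$ be minimal in $\Wb_\Lb w\Wb_{\Fr\Lb}$. Consider the standard parabolic $\Pb_1=(\Pb\cap{}^w\Fr\Pb)\Ub_\Pb$. Every $\Ad_\Fr(\Pb)$-orbit in $\Pb w\Fr(\Pb)$ meets $\Pb_1w\Fr(\Pb)$. For $M\in\DD(\cY_\Pb)$, the sheaves $M$ and $\hc_{\Pb_1\subset\Pb}M$ have the same $!$-restriction to $\Pb_1w\Fr(\Pb)$, up to shift.
\end{lem}
\begin{proof}
The element $g\dot wg'$, with $g\in\Pb$ and $g'\in\Fr\Pb$, is conjugate to $\dot wg'\Fr(g)$. After pullback to $\Kb$, the functor $\hc_{\Pb_1\subset\Pb}$ is a shift of $*$-averaging over left translations by $\Ub_{\Pb_1}=\Ub_\Pb(\Pb\cap{}^w\Fr\Ub_\Pb)$. On $\Pb_1w\Fr(\Pb)$ these translations preserve each $(\Ub_\Pb,\Fr\Ub_\Pb)$-double coset. As $M$ is constant along such cosets, averaging does not change it there.
\end{proof}

\begin{prop}\label{prop:gen}
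We have $\DD(\cY_\Pb)=\bigoplus_\fc\DD^\fc(\cY_\Pb)$, where $\fc$ runs over the $\Fr$-stable orbits of labels. A sheaf lies in $\DD^\fc(\cY_\Pb)$ if and only if its $!$-restrictions (equivalently, its $*$-restrictions) to Lusztig's strata lie in the series with labels in $\fc$.
\end{prop}
\begin{proof}
The summands are orthogonal, by Theorem~\ref{thm:trace} for a union of orbits and the grading by $\cL_\Fr\Xi$. For generation, let $M$ be right orthogonal to all $\tau_\Pb(A)$. We show that $M=0$. Choose an arrow $\Fr(i)\to i$ preserving the Borel pairs in a given component of $\Kb$. It identifies that component with $\Kb_i^\circ$, endowed with a new Frobenius. By restricting $M$ to these components, we may assume that $\Kb=\Gb$.

Suppose that $\Pb=\Gb$. The regular character is a rational combination of the characters of the complexes $\mathrm R\Gamma_c(Y(\dot w))$ \cite[7.5]{DL}. Hence it is a rational combination of the characters of the projective modules $\tau_\Gb(A)$, $A\in\cT$. It pairs nontrivially with every simple module, so every simple module is a quotient of some $\tau_\Gb(A)$. Thus $M=0$.

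In general we use induction on $\Pb$, and show that the $!$-restriction of $M$ to each $\Pb w\Fr(\Pb)$ vanishes. If $\Pb_1\neq\Pb$, then $\hc_{\Pb_1\subset\Pb}M=0$ by induction, and Lemma~\ref{lem:reduction} applies. If $\Pb_1=\Pb$, this restriction is $\iota^RM$ for $v=w$, where $\iota^R$ is the right adjoint of $\iota$. It vanishes by the formula $\iota\tau_\Lb=\tau_\Pb\jmath$ and the previous case for $(\Lb,\Fr_w)$.

Lusztig's strata are defined by repeating the step $\Pb\mapsto\Pb_1$ until it stabilizes at some $\Pb_\infty$. By Lemma~\ref{lem:reduction}, the $!$-restriction of $M$ to a stratum is a shift of the representation $\iota^R\hc_{\Pb_\infty\subset\Pb}M$. If $M\in\DD^\fc$, adjunction shows that this representation is orthogonal to the series with labels outside $\fc$. The converse follows from the direct sum decomposition. In particular, $*$-extension from a stratum preserves series, and by adjunction so does $*$-restriction.
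\end{proof}

\section{Jordan decomposition}

\subsection{Series and the endoscopic equivalence}\label{sec:equiv}

Proposition~\ref{prop:gen} and the formula for $\tau_\Gb\Delta_w$ give (i), and also the decomposition in (v). They show as well that, for $\Hg_\fo$ with its unipotent labels, $\DD^\fc$ is the category $\DD^\unip$ of the introduction.

The grading of $\tr_\Gb(\cT)$ by $\cL_\Fr\Xi_\fo$ gives the action in (ii). It involves no choice, since the block of $\Delta_w$ is the class of $w$. Each block of $\HH$ is generated by its standard objects, which gives the rest of (ii).

Choose an $\Fr$-stable weak pinning of $\Hg_\fo$ by Lemma~\ref{lem:pin}. By Theorem~\ref{thm:trace} and Corollary~\ref{cor:endo}, we may define
\[\EE_\Pb:\ \DD^\fo(\cY_\Pb)\simeq\DD(\tr_\Lb\cT^\Gb)\xrightarrow{\ \epsilon\ }\DD(\tr_\Lb\cT^{\Hg})\simeq\DD^\unip(\cY_\Pb^{\Hg}),\]
and we put $\EE_\fo=\EE_\Gb$. This proves (v). Under $(*)$, the weak pinning does not matter, by Lemmas~\ref{lem:change} and~\ref{lem:twist}.

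The equivalence $\epsilon$ preserves the gradings. On the endoscopic side, the action defined by the grading is the tensor product with pullbacks along $\pi:\cL_\Fr\Hg_\fo\to\cL_\Fr\Xi_\fo$. Indeed, let $\mathcal V$ be a local system and let $A$ lie in the block $\beta$. The projection formula gives $\tau(A)\otimes\pi^*\mathcal V=\tau(A)\otimes\mathcal V_\beta$, and $c_{Z,A}$ acts on the second factor by its degree. This proves (iii) and (iv).

The equivalence $\EE_\fo$ matches projective generators, which proves (viii). By Section~\ref{sec:keller}, the isomorphism
\begin{equation}\label{eq:ext}
\EE_\Pb\circ\tau_\Pb\cong\tau_\Pb\circ\epsilon
\end{equation}
extends from $\cT$ to $\HH$, as a functor of $\cT$-bimodules does, and remains compatible with $c_{Z,-}$ for $Z\in\cT_\Lb$. Applying it to $\Delta_w$ and $\nabla_w$ and using Corollary~\ref{cor:endo} proves (vii).

\subsection{Inversion of $\ell$, isogenies and automorphisms}\label{sec:funct}

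Let $\phi$ be one of the following operations, followed by projection to a stable set of labels $\fc'$:
\begin{itemize}
\item pushforward along an isogeny $\Kb\to\Kb'$ that is bijective on objects and components;
\item pullback along a covering of groupoids $\Kb'\to\Kb$;
\item inversion of $\ell$.
\end{itemize}
We assume that the maps commute with $\Fr$, and we give $\Kb'$ the induced pinning or weak pinning. In each case we get a covering $\cW'\to\cW$ and an equivariant ring map $R\to R'$. In the last case this map is the completion of $R[1/\ell]$ at the points of $\fc'$.

For $M\in\SBim$, the module $M\otimes_RR'$ is an $R'$-bimodule whenever the following left action preserves it: on the $w$-part of the generic fibre, $R'$ acts through $w$. This structure depends only on the Weyl data.

\begin{lem}\label{lem:funct}
Under Theorems~\ref{thm:soergel} and~\ref{thm:trace}, the functor $\phi:\DD^\fc(\cL_\Fr\Kb)\to\DD^{\fc'}(\cL_\Fr\Kb')$ is induced by $M\mapsto M\otimes_RR'$.
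\end{lem}
\begin{proof}
By base change, $\phi$ commutes with $*$, $\Fr$, $\tau$ and $c$. It sends $\hL$ to the sum of the $\hL$ with labels in $\fc'$ above the given one. So it does the same to standard and costandard objects, it preserves $\cT$, and $\phi(\delta)=\delta'$. We obtain a map $\VV(A)\otimes_RR'\to\VV'(\phi A)$, which is monoidal and commutes with $\Fr$. It is bijective on standard objects, hence on $\cT$. In particular it identifies the left actions. The lemma follows from Section~\ref{sec:keller}.
\end{proof}

\emph{Proof of} (x). Apply the lemma to $f_!$, and then to $a^*$ and $b_!$. Both sides are induced by the same map $R\to R'$. The weak pinning induced on $\Hg'_{\fo'}$ defines $\EE_{\fo'}$, by the independence proved above.

\emph{Proof of} (ix). Here $\Gamma_s=1$, so $\Hg_\fo$ has an $\Fr$-stable pinning. Its section identifies all the vertex groups with one pinned group $\Hb$. Apply the lemma to $(\Gb,\fo')$, and to $\Hg_\fo$ with the labels $(s_{\ell'},s_\ell)$ for $s\in\fo'$. These have the same Weyl datum, which is also that of $\Hg_{\fo'}$. So $\EE_\fo[1/\ell]$ is, on the series $\fo'$, the composite of the identifications of the first two categories with $\DD(\tr\,\SBim')$. The Jordan decomposition for $\Hb$ compares the second and third in the same way, and $\EE_{\fo'}$ compares the first and third. This is the assertion.

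\emph{Proof of} (xi). Apply the lemma to $\theta$ and to the isogeny $\Hg_\fo\to\Hg_{\theta\fo}$ that it induces. We get $\EE'\circ\theta_*\cong\theta_*\circ\EE_\fo$, where $\EE'$ is defined by the pinning moved by $t$. Lift $t$ to $\tilde t\in\Tb$. Then $z=\tilde t^{-1}\Fr(\tilde t)$ represents the image of $t$ in $H^1(\Fr,\pi_0\Zb(\Gb))$. By Lemmas~\ref{lem:change} and~\ref{lem:twist}, $\EE_{\theta\fo}$ differs from $\EE'$ by the local system of $\chi_z$, which is $\cL_\theta$.

\subsection{Deligne--Lusztig induction}\label{sec:DL}

It remains to prove (vi). Recall that $\mathrm R_{\dot v,\Pb}=\ch_{\Pb\subset\Kb}\circ\iota$. The functor $\ch_{\Pb\subset\Kb}$ is induced by the obvious functor $\tr_\Lb(\cT)\to\tr_\Kb(\cT)$, so it commutes with the endoscopic equivalences.

For $\iota$, choose an isomorphism $\epsilon(\Delta_v)\cong\Delta_v$ by Corollary~\ref{cor:endo}. It identifies $\epsilon\jmath$ with $\jmath\epsilon$ as functors of left $\cT_\Lb$-modules. Since $\jmath$ is fully faithful, comparing the right actions gives a monoidal isomorphism $\epsilon\Fr_v\cong\Fr_v\epsilon$ on $\cT_\Lb$. Let $\EE'$ be the equivalence for $(\Lb,\Fr_v,\fo^\Lb)$ defined by $\epsilon$ with this Frobenius structure. By \eqref{eq:ext} and the formula $\iota\tau_\Lb=\tau_\Pb\jmath$, we have $\EE_\Pb\iota\cong\iota\EE'$ on $\cT_\Lb$, compatibly with $c$. By Section~\ref{sec:keller} this holds on the whole category. Hence
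\[\EE_\fo\circ\mathrm R_{\dot v,\Pb}\cong\mathrm R^{\Hg}_{\dot v,\Pb}\circ\EE'.\]

We now compare $\EE'$ with $\EE_{\fo^\Lb}$. Restricting Whittaker sheaves to $\Lb$ commutes with convolution by $\cT_\Lb$, and it sends $\delta$ to the corresponding sheaf for $\Lb$. So on both sides, $\VV|_{\cT_\Lb}$ is the Soergel functor of the restricted pinning. By the first assertion of Lemma~\ref{lem:change}, $\epsilon|_{\cT_\Lb}$ is monoidally isomorphic to the equivalence defined by any $\Fr_v$-stable pinning of $\Lb$. Only the Frobenius structures may differ.

By Lemmas~\ref{lem:aut} and~\ref{lem:twist}, it follows that $\EE'$ is the twist of $\EE_{\fo^\Lb}$ by a character $\chi$ of the group $\Gamma_s$ of $\Lb$. By Section~\ref{sec:gamma}, $\chi=\chi_z$ for some $z\in\Zb(\Lb)$. By Lang's theorem, $z=t^{-1}\Fr_v(t)$ for some $t\in\Tb$. Conjugating the pinning of $\Lb$ by $t^{\pm1}$ keeps it $\Fr_v$-stable, and by Lemma~\ref{lem:change} one of the two choices removes the twist. This proves (vi) and completes the proof of Theorem~\ref{thm:main}.\qed

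\end{document}
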